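\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,margin=26mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Jc}{\mathcal{J}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\dG}{\mathrm{d}\Gamma}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\imp}{\mathrm{imp}}
\newcommand{\e}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Non-Fermi liquid scattering in the two-channel Kondo model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The elastic scattering amplitude at the Fermi level governs low temperature transport through a magnetic impurity. In a Fermi liquid it has modulus one. For the two-channel Kondo model, conformal field theory predicts that it vanishes, however weak the antiferromagnetic coupling. We prove this prediction for the isotropic model with linear dispersion and a compactly supported form factor, at all small positive couplings. It follows that the linear conductance tends to one half of its unitary value as the temperature goes to zero. At zero temperature, the probability of elastic scattering vanishes in mean at the Fermi level. We also prove that the impurity spin is screened, for any number of channels. The proof combines a Ward identity for ground states, an exact gauge identity in imaginary time, and a rigorous Wick rotation.
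\end{abstract}

\section{Introduction}

A magnetic impurity in a metal is a basic example of a weak interaction that has strong effects at low temperature \cite{Ko}. We consider the \emph{$k$-channel Kondo model}, in which a spin $1/2$ is coupled antiferromagnetically, with strength $J>0$, to $k$ identical bands of electrons. Our subject is the \emph{elastic amplitude} $\Sc(\e)$, the amplitude for an incoming electron of energy $\e$ to leave the impurity as a single electron. Its value at the Fermi level $\e=0$ distinguishes Fermi liquids, for which $|\Sc(0)|=1$, from non-Fermi liquids.

For \emph{one channel}, Wilson \cite{Wi} and Nozi\`eres \cite{No} concluded that the spin is screened and that a local Fermi liquid forms. For \emph{two or more channels}, Nozi\`eres and Blandin \cite{NB} predicted that the Fermi liquid breaks down. Affleck and Ludwig \cite{AL1,AL2} assumed that the infrared limit is a conformal boundary condition obtained by fusion with the impurity spin, and found
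\begin{equation}\label{eq:AL}
\Sc(0)=\frac{\cos\big(2\pi/(k+2)\big)}{\cos\big(\pi/(k+2)\big)}\;.
\end{equation}
For $k=2$ this is zero: an electron at the Fermi level never comes out as an electron. Maldacena and Ludwig \cite{ML} explained this ``unitarity paradox'' by bosonization. It implies a conductance equal to half of the unitary value \cite{PBGD}, and two-channel behavior has been observed in quantum dots \cite{Po}.

The picture is supported by the Bethe ansatz for integrable regularizations \cite{AD,TW} (see \cite{ZKGA} for recent developments), by the Emery--Kivelson solution at a special anisotropic coupling \cite{EK}, and by numerical renormalization \cite{BFAZ}. We know of no mathematical proof of it. The obstacle is that $J$ is marginally relevant, so that the problem is non-perturbative even when $J$ is small. Rigorous results on Kondo models include Mattis' theorem on the spin of finite volume ground states \cite{Ma}, the structure and complexity theorems of Bravyi and Gosset for general impurities \cite{BG}, and the proof of the one-channel Kondo effect in a hierarchical model by Benfatto, Gallavotti and Jauslin \cite{BGJ}. They do not determine $\Sc$.

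We follow the strategy by which Mastropietro and Porta \cite{MP}, building on \cite{GMP,AMP}, computed the real-time Drude weight of non-integrable spin chains. Conservation laws fix a Euclidean correlation function, and a \emph{Wick rotation} based on the KMS condition transfers the result to real times. In \cite{MP} and in later work such as \cite{GLMP,PSS}, the Euclidean input comes from expansions that converge uniformly in the temperature. No such expansion is available here, and we replace it by two rigidity arguments.

The first concerns the magnetic moment left in a ground state. A Ward identity shows that it is quantized in multiples of $1/2$. At small $J>0$, the polarization of the electrons makes it strictly less than $1/2$. Hence it is zero. The second argument uses a gauge transformation that winds once around the imaginary time circle. It exchanges the Euclidean amplitudes of two electron species, and it multiplies the impurity spin by $-1$. If no moment is left, it has no other effect at low energy. The two amplitudes are then opposite, while by symmetry they are equal.

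The outcome is Theorem \ref{thm:main}, which proves (\ref{eq:AL}) for $k=2$ and all small $J>0$, as energy and temperature go to zero. Several ingredients have well-known ancestors. The polarization is the Knight shift of Yosida \cite{Yo}. The Ward identity is of the kind used for Goldstone's theorem \cite{KRS}, and the idea that conserved currents fix the infrared behavior is that of \cite{AL1}. The winding argument is related to the Friedel--Langreth sum rule \cite{La} and to the twists of \cite{LSM,Os}. Our gauge function is a Euclidean version of the pulses of \cite{LLL}.

Section \ref{sec:def} defines the model and its scattering coefficients, and Section \ref{sec:eucl} their Euclidean counterparts. Section \ref{sec:screen} proves screening and the vanishing of the Euclidean amplitude. Section \ref{sec:wick} contains the main theorem, and Section \ref{sec:concl} lists what remains open. Appendix \ref{app:A} motivates the conductance formula. Appendix \ref{app:B} passes from the elastic amplitude to the elastic probability.

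\section{Scattering coefficients of the Kondo model}\label{sec:def}

We use the usual chiral form of the model \cite{AL1}, in infinite volume. The one-particle space is $L^2(\R)\otimes\C^2\otimes\C^k$. An index $\mu$ collects spin and channel. Let $\psi^+_\mu(u)=\int u(x)\psi^+_\mu(x)\,dx$ and $\psi^-_\mu(u)=\psi^+_\mu(u)^*$ satisfy the canonical anticommutation relations. Let $\mathfrak A$ be the $C^*$-algebra they generate, tensored with the $2\times2$ matrices of the impurity. The impurity spin is $S^j=\sigma^j/2$, $j=1,2,3$.

For $T$ trace class, the second quantization $\dG(T)$ belongs to $\mathfrak A$. We call \emph{local} a polynomial in the $S^j$ and in operators $\dG(T)$ with $T$ trace class on $L^2([-1,1])\otimes\C^{2k}$. For $B$ bounded, or a locally bounded multiplication operator, the rule $[\dG(B),\dG(T)]=\dG([B,T])$ defines a derivation on local operators.

The free dynamics $\tau^0_t$ leaves the impurity fixed and is generated on the electrons by $h=-i\partial_x$. Thus $e^{-ish}u=u_s:=u(\cdot-s)$, and the Fermi energy is $0$. We write $\hat u(\e)=\int e^{-i\e x}u(x)\,dx$, and $P_\pm$ for the projections on $\pm h>0$. Fix a form factor $v\in L^2([-1,1])$ such that
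\[
\|v\|=1\;,\qquad \varrho:=\frac{|\hat v(0)|^2}{2\pi}>0\;.
\]
The number $\varrho$ is the density of states at the impurity. The interaction is
\begin{equation}\label{eq:V}
V=J\sum_{j=1}^3S^j\,\dG\Big(|v\rangle\langle v|\otimes\frac{\sigma^j}{2}\otimes 1\Big)\;.
\end{equation}
Let $\tau_t$ be the dynamics perturbed by $V$. Since $V$ is bounded, there is a unique KMS state $\omega_\beta$ at each inverse temperature $\beta$ \cite[Sect.~5.4.1]{BR}. It is therefore invariant under spin and channel rotations. A \emph{zero temperature state} is a weak-$*$ accumulation point of $\omega_\beta$ as $\beta\to\infty$. Such a state is a ground state, that is, its GNS Hamiltonian $H$ is nonnegative. For a ground state we denote by $\Omega$ the cyclic vector and by $P$ the projection on $\ker H$.

The derivative of $s\mapsto\tau_s(\psi^+_\mu(u_s))$ is $\tau_s(i[V,\psi^+_\mu(u_s)])$. It vanishes when $u_s=0$ on $[-1,1]$. Hence the \emph{incoming and outgoing fields}
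\[
\psi^\pm_{\inn,\mu}(u):=\lim_{s\to-\infty}\tau_s(\psi^\pm_\mu(u_s))\;,\qquad \psi^\pm_{\out,\mu}(u):=\lim_{s\to+\infty}\tau_s(\psi^\pm_\mu(u_s))
\]
exist for compactly supported $u$, and by density for all $u\in L^2$. Each of the two families satisfies the anticommutation relations and evolves under $\tau_t$ as a free field. Moreover, $\psi_\inn(u)=\psi(u)$ if $u$ is supported in $x\le-1$, and $\psi_\out(u)=\psi(u)$ if $u$ is supported in $x\ge1$.

Let $\omega$ be $\omega_\beta$ or a zero temperature state. The \emph{elastic amplitude} is defined by
\begin{equation}\label{eq:S}
\omega\big(\{\psi^-_{\out,\mu}(w),\psi^+_{\inn,\mu}(u)\}\big)=\langle w,\Sc_\omega(h)u\rangle\;.
\end{equation}
Indeed, the left side is translation invariant. It is bounded by $\|w\|\|u\|$, by the Schwarz inequality for the form $\omega(\{A^*,B\})$. So it is given by a multiplier with $|\Sc_\omega(\e)|\le1$, which by symmetry does not depend on $\mu$. We write $\Sc_\beta$ for $\Sc_{\omega_\beta}$.

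Suppose that $u$ is supported in $x\le y$ and $w$ in $x\ge y+2$. At time $s=-1-y$, the two operators in (\ref{eq:S}) are fields with disjoint supports, so they anticommute. By the Paley--Wiener theorem, $\Sc_\omega$ is the boundary value of an analytic function with
\begin{equation}\label{eq:PW}
|\Sc_\omega(z)|\le e^{2\Im z}\;,\qquad \Im z>0\;.
\end{equation}

With $n_\beta(\e)=(1+e^{\beta\e})^{-1}$, the \emph{linear conductance} in units of its unitary value, and the \emph{mean elastic probability} at energies below $\eta$, are
\begin{equation}\label{eq:G}
\mathcal G_\beta:=\int_\R\big(-n_\beta'(\e)\big)\frac{1-\Re\Sc_\beta(\e)}{2}\,d\e\;,\qquad
\mathcal P_\omega(\eta):=\frac1{2\eta}\int_{-\eta}^{\eta}|\Sc_\omega(\e)|^2\,d\e\;.
\end{equation}
The first expression is the standard linear response formula \cite{PBGD}, recalled in Appendix \ref{app:A}. We take it as a definition. In a local Fermi liquid, $\mathcal P_\omega(\eta)\to1$ as $\eta\to0$.

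\section{Euclidean correlations and dressed moments}\label{sec:eucl}

Let $\Omega_\beta$ and $\Lc$ be the GNS vector and the Liouvillean of $\omega_\beta$. We use two standard results of Araki's perturbation theory \cite{Ar,BR,DJP}. The first is that, for $A_0,\dots,A_p\in\mathfrak A$, the function
\begin{equation}\label{eq:tube}
\langle\Omega_\beta,A_0e^{-d_1\Lc}A_1\cdots e^{-d_p\Lc}A_p\Omega_\beta\rangle
\end{equation}
extends from imaginary $d_i$ to an analytic function in the tube $\Re d_i>0$, $\sum\Re d_i<\beta$, where it is bounded by $\prod\|A_i\|$. If $d_i\ge0$ and $\sum d_i\le\beta/2$, one also has
\begin{equation}\label{eq:vec}
\|e^{-d_1\Lc}A_1\cdots e^{-d_p\Lc}A_p\Omega_\beta\|\le\prod_{i=1}^p\|A_i\|\;.
\end{equation}
For even operators and times $\beta/2>s_0>\dots>s_p>-\beta/2$, the Euclidean correlation $\langle\T A_0(s_0)\cdots A_p(s_p)\rangle_\beta$ is (\ref{eq:tube}) with $d_i=s_{i-1}-s_i$. It is extended by symmetry to the other orderings. The second result is the Dyson formula. If $Y$ is such a product and a superscript $0$ refers to $J=0$, then
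\begin{equation}\label{eq:dyson}
\langle\T Y\rangle_\beta=\frac{\langle\T Y e^{-\int V}\rangle^0_\beta}{\langle\T e^{-\int V}\rangle^0_\beta}\;,
\end{equation}
where the integrals run over $[-\beta/2,\beta/2]$ and the series converge absolutely.

In the free state, the impurity is traced out and the electrons obey the Wick rule. The field at position $x$ and imaginary time $s$ depends only on $z=x+is$, and
\begin{equation}\label{eq:prop}
\langle\T\psi^-_\mu(z)\psi^+_\mu(z')\rangle^0_\beta=G(z-z'):=\frac{i}{2\pi[z-z']}\;,\qquad [z]:=\frac\beta\pi\sinh\frac{\pi z}{\beta}\;.
\end{equation}

Fix $u\in C_c^\infty((-2,-1))$ and $w\in C_c^\infty((1,2))$, and set $u^L=L^{-1/2}u(\cdot/L)$, and likewise $w^L$. The \emph{Euclidean amplitude} at scale $L$ is the equal-time correlation across the impurity,
\begin{equation}\label{eq:E}
E_{\beta,L}:=\omega_\beta\big(\psi^-_\mu(w^L)\psi^+_\mu(u^L)\big)\;.
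\end{equation}
For $J=0$ it depends only on $\beta/L$, and it is of order one for $\beta\ge L$.

Finally, we attach a local operator to each symmetry. A symmetry generator is $\Nc_g=\dG(g)+g_\imp$, where $g$ is a traceless Hermitian matrix on $\C^2\otimes\C^k$, $g_\imp$ acts on the impurity, and $[\Nc_g,V]=0$. The corresponding \emph{dressed moment} is
\begin{equation}\label{eq:Q}
Q_g:=g_\imp+i[\dG(xg),V]\;.
\end{equation}
It is local and self-adjoint. Formally, it differs from $\Nc_g$ by the time derivative of $\dG(xg)$. Spin rotations, with $g=\frac12\sigma^j\otimes1$ and $g_\imp=S^j$, give moments $Q^j$. For $k=2$, channel rotations, with $g=1\otimes\frac12\sigma^j$ and $g_\imp=0$, give moments $F^j$. Each triple transforms as a vector under its own rotation group. We shall also need
\begin{equation}\label{eq:K}
K:=Q^3+F^3\;.
\end{equation}

\section{Screening and vanishing of the Euclidean amplitude}\label{sec:screen}

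\begin{thm}{\bf (Screening and Euclidean amplitude.)}\label{thm:eucl}
For every $k\ge1$ and every form factor $v$ as above, there is $J_0>0$ such that the following holds for $0<J<J_0$.
\begin{itemize}
\item[(i)] Let $X$ be $S^j$ or $Q^j$, or, if $k=2$, $F^j$ or $K$. Then $PXP=0$ in every ground state, and
\begin{equation}\label{eq:decay}
\lim_{s\to\infty}\ \sup_{\beta\ge2s}\ \langle\T X(s)X(0)\rangle_\beta=0\;.
\end{equation}
\item[(ii)] If $k=2$, then $\displaystyle\lim_{L\to\infty}\sup_{\beta\ge L}|E_{\beta,L}|=0$.
\end{itemize}
\end{thm}

By item (i), the local susceptibility $\int_0^\beta\langle S^3(s)S^3(0)\rangle_\beta\,ds$ is $o(\beta)$, so there is no Curie law. The proof uses two consequences of gauge invariance, which hold at any coupling.

\begin{prop}\label{prp:tech}
Let $J\in\R$.
\begin{itemize}
\item[(i)] In every ground state, for every symmetry generator $\Nc_g$ and every local operator $X$,
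\begin{equation}\label{eq:ward}
[PQ_gP,PXP]=P[\Nc_g,X]P\;.
\end{equation}
\item[(ii)] Let $k=2$, and let $M_\beta(s_1,\dots,s_p)$ be the supremum of $|\langle\T A(0)K(s_1)\cdots K(s_p)\rangle_\beta|$ over even $A\in\mathfrak A$ with $\|A\|\le1$. There is a constant $C$, independent of $\beta\ge L\ge4$, such that
\begin{equation}\label{eq:wind}
|E_{\beta,L}|\le\frac CL+\sum_{p\ge1}\frac{C^p}{p!}\int_{[-\beta/2,\beta/2]^p}M_\beta(s_1,\dots,s_p)\prod_{i=1}^p\frac{L\,ds_i}{L^2+s_i^2}\;.
\end{equation}
\end{itemize}
\end{prop}

We first derive the theorem from the proposition.

\begin{proof}[Proof of Theorem \ref{thm:eucl}]
\emph{The moment is less than $1/2$.} Write $Q^3=S^3+JY$, where
\[
Y=\sum_jS^j\,\dG\Big(i\Big[x\otimes\frac{\sigma^3}2,\ |v\rangle\langle v|\otimes\frac{\sigma^j}2\Big]\otimes1\Big)
\]
does not depend on $J$. Let $\omega_0$ be a ground state of $\tau^0$. By positivity of the energy, $\psi^-(P_+u)$ and $\psi^+(P_-u)$ annihilate its GNS vector. So $\omega_0$ restricts to the Fermi sea on the electrons. The Fermi sea is pure, and therefore $\omega_0$ is its product with a state of the impurity. Since $x=i\partial_\e$ in Fourier space,
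\[
\mathrm{Tr}\,P_-\,i\big[x,|v\rangle\langle v|\big]=-\int_{-\infty}^0\frac{d\e}{2\pi}\,\partial_\e|\hat v(\e)|^2=-\varrho\;.
\]
Taking also the trace over spin and channel, we get
\begin{equation}\label{eq:knight}
\omega_0(Y)=-\frac{k\varrho}{2}\,\omega_0(S^3)\;.
\end{equation}

We claim that, for small $J>0$, every ground state satisfies $\omega(Q^3)<1/2$. Otherwise there are $J_n\downarrow0$ and ground states $\omega_n$ at coupling $J_n$ with $\omega_n(S^3)+J_n\omega_n(Y)\ge1/2$. A subsequence converges to a ground state $\omega_0$ of $\tau^0$ \cite[Sect.~5.3]{BR}, and necessarily $\omega_0(S^3)=1/2$. By (\ref{eq:knight}), $\omega_n(Y)\to-k\varrho/4<0$. Since $\omega_n(S^3)\le1/2$, this is a contradiction.

The set of ground states is compact and rotation invariant, and every unit vector of $\ker H$ defines a ground state. Hence, in every ground state,
\[
m:=\max_j\|PQ^jP\|<1/2\;.
\]
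For small $J$ the same bound holds for the $F^j$, because $\|F^j\|=O(J)$.

\emph{The moment is zero.} By (\ref{eq:ward}), the operators $q^j=PQ^jP$ satisfy $[q^1,q^2]=iq^3$ and its cyclic permutations. Thus $m\le2m^2$, which forces $m=0$. In the same way $PF^jP=0$, and hence $PKP=0$. Applying (\ref{eq:ward}) to $X=S^j$ now gives $PS^jP=0$.

To prove (\ref{eq:decay}), write $\langle\T X(s)X(0)\rangle_\beta=\int e^{-sE}\,d\nu_\beta(E)$, where $\nu_\beta$ is the spectral measure of $\Lc$ in $X\Omega_\beta$. This function of $s\in[0,\beta]$ is convex, and it is symmetric about $\beta/2$ by the KMS condition. So it is nonincreasing on $[0,\beta/2]$. Suppose that it exceeds $\delta>0$ along sequences $s_n\to\infty$, $\beta_n\ge2s_n$. We may assume that $\omega_{\beta_n}$ converges to a ground state. The real-time correlations then converge, so $\nu_{\beta_n}$ converges weakly to the spectral measure of $H$ in $X\Omega$. The bound $\int e^{-2sE}\,d\nu_{\beta_n}\le\|X\|^2$ gives uniform integrability. Therefore $\langle X\Omega,e^{-sH}X\Omega\rangle\ge\delta$ for every $s$, which contradicts $PX\Omega=0$. This proves item (i).

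\emph{The Euclidean amplitude.} Take sequences with $L_n\to\infty$ and $\beta_n/L_n\to\theta\in[1,\infty]$. We have $M_\beta\le\|K\|^p$. By (\ref{eq:wind}) and dominated convergence, it suffices to show that
\begin{equation}\label{eq:M0}
M_{\beta_n}(L_ns_1,\dots,L_ns_p)\to0
\end{equation}
for distinct nonzero $s_i\in(-\theta/2,\theta/2)$.

Let $A_n$ be any even operators of norm at most one. In the time-ordered product, either the first or the last factor is $K$. By complex conjugation we may assume that it is the last. Let $\Phi_n(d_1,\dots,d_p)$ be the corresponding function (\ref{eq:tube}), evaluated at $L_nd_1,\dots,L_nd_p$. On each compact subset of the tube $\Re d_i>0$, $\sum\Re d_i<\theta$, the $\Phi_n$ are eventually analytic and uniformly bounded. For real $d_i>0$ with $\sum d_i<\theta/2$, the Schwarz inequality and (\ref{eq:vec}) give
\[
|\Phi_n|\le\|K\|^{p-1}\,\|e^{-L_nd_p\Lc/2}K\Omega_{\beta_n}\|=\|K\|^{p-1}\langle\T K(L_nd_p)K(0)\rangle_{\beta_n}^{1/2}\;.
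\]
The right side tends to zero by (\ref{eq:decay}). By Vitali's theorem, $\Phi_n\to0$ in the whole tube. This proves (\ref{eq:M0}) and item (ii).
\end{proof}

\begin{rem}
The size and the sign of $J$ enter only through the bound $m<1/2$ and its analogue for the $F^j$. For any real $J$, the ground state moments form representations of $su(2)$. If $k=2$ and these are all trivial, then item (ii), and with it Theorem \ref{thm:main} below, still holds. For $J<0$ the correction (\ref{eq:knight}) increases the moment, in agreement with the expected free spin.
\end{rem}

It remains to prove the proposition.

\begin{proof}[Proof of Proposition \ref{prp:tech}]
\emph{Item (i).} Let $f\in C_c^\infty(\R)$ be real, and set $\check f(s)=f(-s)$. Let $\chi_\Lambda$ be the convolution with a smooth, even, nonnegative approximate identity supported in $[-1/\Lambda,1/\Lambda]$. The operator $\chi_\Lambda f\chi_\Lambda$ is trace class, and it converges strongly to $f$ as $\Lambda\to\infty$. Define
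\[
N_\Lambda(s):=\tau_s\Big(\dG(\chi_\Lambda f_s\chi_\Lambda\otimes g)+\check f(s)\,g_\imp\Big)\;.
\]
The translation of $f$ compensates the free evolution, so
\[
N_\Lambda'(s)=\tau_s\Big(i\big[V,\dG(\chi_\Lambda f_s\chi_\Lambda\otimes g)+\check f(s)g_\imp\big]+\check f'(s)g_\imp\Big)\;.
\]
This vanishes for large $|s|$. Call $\Jc^\inn_\Lambda(f)$ and $\Jc^\out_\Lambda(f)$ the constant values of $N_\Lambda$ for $s\to-\infty$ and $s\to+\infty$. They are equal to $\dG(\chi_\Lambda f\chi_\Lambda\otimes g)$, written with incoming and outgoing fields respectively.

As $\Lambda\to\infty$, the commutator converges boundedly in norm. By $[\Nc_g,V]=0$, its limit is $i[V,\dG((f_s-\check f(s))g)]$. On $[-1,1]$ we expand $f_s(x)-\check f(s)=-x\check f'(s)+O(f'')$. Recalling (\ref{eq:Q}),
\begin{equation}\label{eq:cont}
\lim_{\Lambda\to\infty}N'_\Lambda(s)=\check f'(s)\,\tau_s(Q_g)+R_s\;,\qquad \|R_s\|\le C\sup_{|y-s|\le1}|\check f''(y)|\;.
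\end{equation}
When $f$ is replaced by $f^{(L)}:=f(\cdot/L)$, we have $\int\|R_s\|\,ds=O(1/L)$.

Let $\xi\in\ker H$ and $\sharp=\inn,\out$. Since $H\ge0$, the operators $\psi^-_\sharp(P_+u)$ and $\psi^+_\sharp(P_-u)$ annihilate $\xi$. Since also $\mathrm{tr}\,g=0$, the vector $\Jc^\sharp_\Lambda(f)\xi$ is a free particle-hole pair on top of $\xi$, with wave function $P_+\chi_\Lambda f\chi_\Lambda P_-\otimes g$. It converges as $\Lambda\to\infty$ to a vector $\Jc^\sharp(f)\xi$. The spectral measure of $H$ in this vector is a constant multiple of $\|\xi\|^2E|\hat f(E)|^2dE$ on $(0,\infty)$. In particular,
\begin{equation}\label{eq:half}
\|\Jc^\sharp(f)\xi\|\le C\|f\|_{1/2}\|\xi\|\;,\qquad \|f\|_{1/2}^2:=\int|E|\,|\hat f(E)|^2\,dE\;.
\end{equation}
The norm $\|f^{(L)}\|_{1/2}$ does not depend on $L$. As $L\to\infty$, the spectral measure concentrates near $E=0$, and it has no atom there. Hence $\Jc^\sharp(f^{(L)})\xi\to0$ weakly.

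Now choose $f=1$ near the origin, and $L$ large. Then $[N_\Lambda(0),X]\to[\Nc_g,X]$ as $\Lambda\to\infty$. Integrating (\ref{eq:cont}) over $s<0$,
\[
\lim_{\Lambda\to\infty}[\Jc^\inn_\Lambda(f^{(L)}),X]=[\Nc_g,X]-[\overline Q_L,X]+O(1/L)\;,\qquad \overline Q_L:=\int_{-\infty}^0\check f'(s)\,\tau_{Ls}(Q_g)\,ds\;.
\]
Take the matrix element between $\xi,\xi'\in\ker H$, and let $L\to\infty$. The left side is
\[
\langle\Jc^\inn(f^{(L)})\xi,X\xi'\rangle-\langle X^*\xi,\Jc^\inn(f^{(L)})\xi'\rangle\;,
\]
which tends to zero. Since $\int_{-\infty}^0\check f'=1$, the spectral theorem gives $\overline Q_L\xi\to PQ_g\xi$, and likewise for $\xi'$. This proves (\ref{eq:ward}).

\medskip
\emph{Item (ii).} Consider the two species $A=(\uparrow,1)$ and $B=(\downarrow,2)$, with number operators $N_A$, $N_B$. The sum of the third spin generator and the third channel generator is $S^3+N_A-N_B$. Its dressed moment is
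\[
K=S^3+i[D,V]\;,\qquad D:=\dG\big(x(1_A-1_B)\big)\;.
\]
Let $p,p'$ be nonvanishing continuous functions on $[-1,1]$. For a local operator $X$, denote by $X[p,p']$ the result of the substitutions
\[
\psi_A^\mp(x)\to p(x)^{\pm1}\psi_A^\mp(x)\;,\qquad \psi_B^\mp(x)\to p'(x)^{\pm1}\psi_B^\mp(x)\;.
\]

We first trade the two external fields for such a substitution. Fix $a\in[-3L,-L/2]$ and $b\in[L/2,3L]$, and let
\[
r(z):=\frac{[z-b]}{[z-a]}\;,\qquad r^s(x):=r(x+is)\;.
\]
The function $r$ has period $i\beta$, and it has no zeros or poles in $|\Re z|\le1$. The elementary identity $[b-z'][z-a]-[b-a][z-z']=[b-z][z'-a]$ gives
\begin{equation}\label{eq:cauchy}
G(z-z')-\frac{G(z-a)G(b-z')}{G(b-a)}=\frac{r(z)}{r(z')}\,G(z-z')\;.
\end{equation}
After smearing in $x$ and $x'$, this extends by continuity to equal times. The Wick rule expresses free correlations as determinants, and the left side of (\ref{eq:cauchy}) is the Schur complement of the entry $G(b-a)$. Therefore, for local operators $X_i$,
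\begin{equation}\label{eq:insert}
\Big\langle\T\psi^-_A(b)\psi^+_A(a)\prod_iX_i(s_i)\Big\rangle^0_\beta=G(b-a)\Big\langle\T\prod_iX_i[r^{s_i},1](s_i)\Big\rangle^0_\beta\;.
\end{equation}
The same holds for $B$, with $X_i[1,r^{s_i}]$. The left side is defined by the Wick rule, with the external fields at time $0$. The right side involves only bounded operators. This shows that all the series below converge absolutely, uniformly in $a$ and $b$.

Next we move $r$ from $A$ to $B$. Let $\lambda(s)$ be a continuous branch of $\log r(is)$, and let $q^s=e^{-\lambda(s)}r^s$. With $\kappa(z)=\frac\pi\beta\coth\frac{\pi z}\beta$, we have
\[
\lambda'(s)=i\big(\kappa(is-b)-\kappa(is-a)\big)\;,\qquad \int_{-\beta/2}^{\beta/2}\kappa(x+is)\,ds=\pi\,\mathrm{sign}(x)\;.
\]
Since $a<0<b$, it follows that
\begin{equation}\label{eq:winding}
\lambda(\beta/2)-\lambda(-\beta/2)=-2\pi i\;.
\end{equation}
The operator $V[q^s,1]$ commutes with $S^3+N_A-N_B$. Conjugating it by $e^{-\lambda N_A}$ is thus the same as conjugating it by $e^{\lambda(S^3-N_B)}$. This means that
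\begin{equation}\label{eq:gauge}
V[r^s,1]=e^{\lambda(s)S^3}\,\big(V[q^s,1/q^s]\big)[1,r^s]\,e^{-\lambda(s)S^3}\;.
\end{equation}

The impurity has no free dynamics. In a time-ordered product, the conjugating factors in (\ref{eq:gauge}) therefore combine to $\T e^{-\int\lambda'S^3}$, except for one factor left over when the trace is closed. By (\ref{eq:winding}), that factor is $e^{-2\pi iS^3}=-1$. We apply (\ref{eq:insert}) for $A$, then (\ref{eq:gauge}), and then (\ref{eq:insert}) for $B$ in the opposite direction. The result is the exact identity
\begin{equation}\label{eq:exact}
\big\langle\T\psi^-_A(b)\psi^+_A(a)\,e^{-\int V}\big\rangle^0_\beta=-\big\langle\T\psi^-_B(b)\psi^+_B(a)\,e^{-\int(V+W)}\big\rangle^0_\beta\;,
\end{equation}
where
\[
W(s):=V[q^s,1/q^s]-V+\lambda'(s)S^3\;.
\]

We now estimate $W$. For $|\Re z|\le4\beta$ and $|\Im z|\le\beta/2$, scaling gives $|\kappa^{(n)}(z)|\le C_n|z|^{-n-1}$ for all $n\ge0$. Hence, for $z=x+is$ with $|x|\le1$ and $|s|\le\beta/2$,
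\[
|(\log r)'(z)|\le\frac{CL}{L^2+s^2}\;,\qquad |(\log r)''(z)|\le\frac{C}{L^2+s^2}\;.
\]
For the first bound when $|s|\ge L$, integrate $\kappa'$ from $z-b$ to $z-a$. It follows that $q^s(x)=1-ix\lambda'(s)+O((L^2+s^2)^{-1})$. To first order, the substitution changes $V$ by $\lambda'(s)\,i[D,V]$. So
\[
W(s)=\lambda'(s)K+\widetilde W(s)\;,\qquad |\lambda'(s)|\le\frac{CL}{L^2+s^2}\;,\qquad \|\widetilde W(s)\|\le\frac{C}{L^2+s^2}\;.
\]
The last bound holds for the trace norms of the one-particle kernels in $\widetilde W$. Derivatives of any fixed order in $a/L$ and $b/L$ satisfy the same bounds.

Multiply by a smooth cutoff in $(a/L,b/L)$ that equals one on $[-2,-1]\times[1,2]$, and expand in Fourier series. On this rectangle we obtain
\[
W(s)=\sum_{n\in\mathbb Z^2}e^{i(n_1a+n_2b)/L}\big(c_n(s)K+\widetilde W_n(s)\big)\;,
\]
\[
\sum_n|c_n(s)|\le\frac{CL}{L^2+s^2}\;,\qquad\sum_n\|\widetilde W_n(s)\|\le\frac{C}{L^2+s^2}\;.
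\]

Finally, integrate (\ref{eq:exact}) against $\overline{w^L(b)}\,u^L(a)$, divide by $\langle\T e^{-\int V}\rangle^0_\beta$, and expand in powers of $W$. The phases $e^{i(n_1a+n_2b)/L}$ are absorbed in the two test functions, without changing their norms. By (\ref{eq:dyson}), each term is an interacting Euclidean correlation of bounded operators. The left side is $E_{\beta,L}$. The term of order zero on the right side is $-E_{\beta,L}$, because (\ref{eq:E}) does not depend on the species. By the bound on (\ref{eq:tube}), the terms containing at least one $\widetilde W_n$ add up to $O(1/L)$. The remaining terms are bounded by the series in (\ref{eq:wind}).
\end{proof}

\section{Vanishing of the real-time amplitude}\label{sec:wick}

The identity (\ref{eq:exact}) is a statement in imaginary time. On the real time axis, the gauge function $r$ would have a zero and a pole. We now use the KMS condition to carry its consequence over to the scattering amplitude.

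\begin{thm}{\bf (Non-Fermi liquid scattering.)}\label{thm:main}
Let $k=2$ and $0<J<J_0$. For every $z$ with $\Im z>0$ and every $\varphi\in L^1(\R)$,
\begin{equation}\label{eq:main}
\lim_{L\to\infty}\sup_{\beta\ge L}|\Sc_\beta(z/L)|=0\;,\qquad \lim_{L\to\infty}\sup_{\beta\ge L}\Big|\int_\R\varphi(\e)\,\Sc_\beta(\e/L)\,d\e\Big|=0\;.
\end{equation}
Moreover, for every zero temperature state $\omega$,
\begin{equation}\label{eq:main2}
\lim_{\eta\to0^+}\Sc_\omega(i\eta)=0\;,\qquad \lim_{\eta\to0^+}\mathcal P_\omega(\eta)=0\;.
\end{equation}
\end{thm}

Choosing $L=\beta$ and $\varphi=-n_1'$ in (\ref{eq:main}), we obtain the conductance:
\begin{equation}\label{eq:half-cond}
\lim_{\beta\to\infty}\mathcal G_\beta=\frac12\;.
\end{equation}
This value depends neither on $J$ nor on $v$. No particle-hole symmetry is assumed.

\begin{proof}
For $L>1$, the fields in (\ref{eq:E}) are outgoing and incoming fields. The KMS condition gives
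\[
\omega_\beta\big(\psi^+_\inn(u)\psi^-_\out(w)\big)=\omega_\beta\big(\psi^-_\out(w)\psi^+_\inn(e^{-\beta h}u)\big)
\]
for $u$ of bounded energy support. Together with (\ref{eq:S}) and a density argument, this yields
\[
E_{\beta,L}=\int_\R\frac{d\e}{2\pi}\,\frac{\Sc_\beta(\e)}{1+e^{-\beta\e}}\iint da\,db\ \overline{w^L(b)}\,u^L(a)\,e^{i\e(b-a)}\;.
\]
The double integral is entire in $\e$. In the upper half-plane it is bounded by a constant times $(1+|\e|)^{-2}e^{-2L\Im\e}$. By (\ref{eq:PW}), we can move the contour to $\Im\e=2\pi N/\beta$ and let $N\to\infty$. We collect the poles of the Fermi factor, at $\e=i\pi(2n+1)/\beta$, each of residue $1/\beta$. With $\theta=\beta/L$, we find the \emph{Wick rotation} formula
\begin{equation}\label{eq:wick}
E_{\beta,L}=i\iint da\,db\ \overline{w(b)}\,u(a)\int_0^\infty e^{-\eta(b-a)}\,\Sc_\beta(i\eta/L)\,dm_\theta(\eta)\;,
\end{equation}
where
\[
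m_\theta:=\frac1\theta\sum_{n\ge0}\delta_{\pi(2n+1)/\theta}\;.
\]

Take any sequences with $L_n\to\infty$ and $\beta_n\ge L_n$. By (\ref{eq:PW}) and Montel's theorem, we can pass to a subsequence along which $\beta_n/L_n\to\theta\in[1,\infty]$, and $\Sc_{\beta_n}(z/L_n)$ converges locally uniformly in $\Im z>0$ to an analytic function $\sigma$ with $|\sigma|\le1$. Set $dm_\infty=d\eta/2\pi$. The right side of (\ref{eq:wick}) converges, by (\ref{eq:PW}), and the left side tends to zero, by Theorem \ref{thm:eucl}. Since $u$ and $w$ are arbitrary,
\[
\int_0^\infty e^{-\eta y}\,\sigma(i\eta)\,dm_\theta(\eta)=0\qquad\text{for }2<y<4\;.
\]
By uniqueness of the Laplace transform, $\sigma(i\eta)=0$ on the support of $m_\theta$. If $\theta=\infty$, this gives $\sigma\equiv0$. If $\theta<\infty$, the zeros $i\pi(2n+1)/\theta$ violate the Blaschke condition, because $\sum1/(2n+1)=\infty$. As $\sigma$ is bounded, again $\sigma\equiv0$. This proves the first limit in (\ref{eq:main}).

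The function $e^{2i\e/L}\Sc_\beta(\e/L)$ is bounded by one, and we have just shown that its Poisson integrals tend to zero. Poisson kernels span a dense subspace of $L^1(\R)$, so the second limit in (\ref{eq:main}) follows.

If $\omega_{\beta_n}\to\omega$, then $\Sc_{\beta_n}\to\Sc_\omega$ in the weak-$*$ sense, by (\ref{eq:S}), and hence pointwise in the upper half-plane. So both limits in (\ref{eq:main}) hold for $\Sc_\omega$ as well. This gives the first limit in (\ref{eq:main2}). The second is proved in Appendix \ref{app:B}.
\end{proof}

\begin{rem}
The scale $L$ may be as large as $\beta$. This is why (\ref{eq:half-cond}) concerns the d.c.\ conductance at positive temperature, with the limit $\beta\to\infty$ taken last. No frequency has to be approximated by a Matsubara frequency, as in \cite{MP}, because the bound (\ref{eq:PW}) lets the Matsubara values determine the amplitude.
\end{rem}

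\section{Conclusions}\label{sec:concl}

We have shown that the weakly coupled two-channel Kondo model is not a Fermi liquid. Its spin is screened, its elastic amplitude vanishes at the Fermi level, and its conductance tends to half of the unitary value. The proof uses no integrability and assumes no conformal invariance. Weak coupling is used only to fix a quantized moment, and the renormalization group flow is never followed.

Several questions are left open. The argument gives no rate, so it does not yield the predicted $\beta^{-1/2}$ correction to the conductance, nor the residual entropy $\frac12\log2$. We have not excluded a free moment at large $J>0$, and we have used the linear dispersion in (\ref{eq:cauchy}). For $k\ge3$ we prove screening but not (\ref{eq:AL}). The restriction to $k=2$ comes from (\ref{eq:gauge}), where a single symmetry generator must act on just two electron species.

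\appendix
\section{Formal derivation of the conductance formula}\label{app:A}

This appendix only motivates the definition (\ref{eq:G}), following \cite{PBGD}. It is not used in the proofs.

Suppose that channel $1$ is the even combination of a source lead and a drain lead. The odd combination $\phi$ does not couple to the impurity. For each spin, the difference between the densities in source and drain is $\psi^+\phi^-+\phi^+\psi^-$. Give the incoming electrons in the two leads chemical potentials $\pm U/2$. To first order in $U$, this creates a correlation $-\frac U2n_\beta'(\e)$ between $\psi_\inn$ and $\phi$ at energy $\e$.

Since $\phi$ is free, the Kubo formula factorizes. The correlation between $\psi_\out$ and $\phi$ is the incoming one multiplied by $\Sc_\beta(\e)$ or its conjugate. So the incoming density difference is $U/2\pi$, and the outgoing one is $\frac U{2\pi}\int(-n_\beta')\Re\Sc_\beta$. The current from source to drain is half of the incoming value minus the outgoing value. Summing over the two spins gives $\frac U\pi\,\mathcal G_\beta$, and $1/\pi$ is $2e^2/h$ in our units.

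\section{From the elastic amplitude to the elastic probability}\label{app:B}

We prove the second limit in (\ref{eq:main2}). The weak convergence of $\Sc_\omega(\cdot/L)$ to zero would still allow elastic scattering with a time delay much longer than $L$. We exclude this by spin conservation.

Fix a species with spin up, and let $g=\frac12\sigma^3\otimes1$. Let $u\in C_c^\infty((-1,1))$ be nonnegative with $\|u\|=1$, so that $\hat u\ne0$ on $[-1,1]$. Let $f\in C_c^\infty(\R)$ be real and equal to one on $[-1,1]$. Set
\[
\Phi_L=\psi^+_\inn(u^L)\Omega\;,\qquad Z_L=\int_\R\check f'(s)\,\tau_{Ls}(Q^3)\,ds\;,\qquad \mathcal M=\Sc_\omega(h)P_+\;.
\]
By (\ref{eq:S}) and positivity of the energy, $\langle\psi^+_\out(w)\Omega,\psi^+_\inn(u')\Omega\rangle=\langle w,\mathcal Mu'\rangle$ for all $w,u'\in L^2$.

We first show that $\|Z_L\Phi_L\|\to0$, by an argument of Reeh--Schlieder type \cite{RS}. The vector $Z_Le^{itLH}\Phi_L$ is analytic in $\Im t>0$. On the closed half-plane it is bounded and Lipschitz in $t$, uniformly in $L$, because $\|LH\Phi_L\|\le\|u'\|$. For real $t$ it equals $Z_L\psi^+_\inn((u_{-t})^L)\Omega$. There is a $t_0$ such that, for $t\ge t_0$, this wave packet is still incoming at all the times that occur in $Z_L$. The two operators then commute, and the norm is at most $\|Z_L\Omega\|$, which tends to zero by the spectral theorem. By the two-constants theorem, the vector tends to zero at each point of the open half-plane. By the Lipschitz bound, it does so at $t=0$.

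Next, (\ref{eq:cont}) gives $\Jc^\out_\Lambda(f^{(L)})-\Jc^\inn_\Lambda(f^{(L)})\to Z_L+O(1/L)$ as $\Lambda\to\infty$. Take the matrix element between $\psi^+_\out(w)\Omega$ and $\Phi_L$. Commute $\Jc^\out_\Lambda$ to the left and $\Jc^\inn_\Lambda$ to the right, using
\[
[\Jc^\sharp_\Lambda(f),\psi^+_\sharp(u')]=\tfrac12\psi^+_\sharp(\chi_\Lambda f\chi_\Lambda u')\;.
\]
The terms in which a current acts on $\Omega$ are bounded by (\ref{eq:half}). Taking the supremum over $\|w\|\le1$,
\[
\big\|(f^{(L)}\mathcal M-\mathcal Mf^{(L)})u^L\big\|\le C\|f\|_{1/2}+2\|Z_L\Phi_L\|+O(1/L)\;.
\]
Let $y_L=\Sc_\omega(h/L)P_+u$. Since $fu=u$, rescaling gives
\[
\limsup_{L\to\infty}\|(1-f)y_L\|\le C\|f\|_{1/2}\;.
\]

The functions $y_L$ are bounded in $H^1(\R)$, and they tend to zero weakly by (\ref{eq:main}). So $\|fy_L\|\to0$, by Rellich's theorem. A logarithmic cutoff $f$ makes $\|f\|_{1/2}$ arbitrarily small. Hence $\|y_L\|\to0$, which implies
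\[
\int_0^1|\Sc_\omega(\e/L)|^2\,d\e\to0\;.
\]
The same argument, with $\psi^+$ and $\psi^-$ exchanged, gives the corresponding limit for the integral over $[-1,0]$. Therefore $\mathcal P_\omega(1/L)\to0$. \qed

\end{document}
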